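# Random-cluster model with cluster weight below one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loops of the self-dual random-cluster model on the square lattice have a conformally invariant scaling limit for all cluster weights in an interval $q_0\le q<1$, where positive association fails. The model is treated as a perturbation of percolation, which is controlled by the disorder observable of Khristoforov and Smirnov.

## 1. Introduction

Fortuin and Kasteleyn [FK] introduced the random-cluster model as a common language for percolation and the Potts models. Each open edge gets a weight $p/(1-p)$ and each cluster a weight $q$. On the square lattice the model is self-dual when $p/(1-p)=\sqrt q$. For $0<q\le4$ its interfaces are then conjectured to have a conformally invariant limit, described by $\mathrm{SLE}_\kappa$ and $\mathrm{CLE}_\kappa$ with $\sqrt q=-2\cos(4\pi/\kappa)$ [RS, Sh].

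Conformal invariance was proved for $q=2$ in [Sm2] and for the spanning tree ($q=0$) in [LSW]. The whole range $1\le q\le4$ was settled in the recent preprints [O1, O2]; see also [ADHLM] for $q=4$.

For $0<q<1$ the FKG inequality fails, and most of the theory goes with it [G2]. To our knowledge, even the Russo–Seymour–Welsh (RSW) estimates were not known for any such $q$. Beffara and Gayet [BG], who proved them for the weakly antiferromagnetic Ising model, list this case as open.

We prove these estimates, and the existence of a conformally invariant limit, for an interval of $q$ below $1$. The interval is not explicit, and we do not identify the limit with $\mathrm{CLE}_\kappa$. Of the 2026 results we use only the case $q=1$ of [O1].

A small region affects distant connections through four arms, whose probability decays with exponent $5/4$. To sum over all regions one needs an exponent larger than $2$. We show that the symmetries of the model cancel everything up to this order. The cancellation comes from the idea of [KS]: one end of an interface is moved into the domain as a disorder, and suitably weighted link patterns give an exactly holomorphic function of its position. Applied in an annulus, this expands the four-arm probability as a Laurent series.

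A related observable with two interior points appears in [KSS]. The exponents we meet are those of the Coulomb gas [DSZ]. The plan of deriving universality from cancellations between pivotal probabilities is due to Beffara [B], and rotational symmetry plays a similar role in Feng's heuristics for the Ising model [F]. Crossing estimates are propagated from scale to scale in [BG], and describing loops by homotopy classes follows Kenyon [K].

### 1.1. Random-cluster model

A *smooth domain* is a bounded simply connected domain $\Omega$ with $C^\infty$ boundary. Consider the edges of $\delta\mathbb Z^2$ with midpoints in $\Omega$. The measure $\mathbb P_q$ gives a set $\omega$ of open edges a probability proportional to $\sqrt q^{\,|\omega|}q^{\#\text{clusters}}$. The interfaces between clusters and dual clusters form a collection of loops $\Gamma^\delta$.

Two collections are *$\varepsilon$-close* if some partial matching covers all their loops of diameter larger than $\varepsilon$, and matched loops are at uniform distance at most $\varepsilon$ after reparametrization.

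**Theorem 1.** *There is $q_0<1$ such that for every $q\in[q_0,1]$ and every smooth domain $\Omega$, the loops $\Gamma^\delta$ converge in law as $\delta\searrow0$ to a collection $\Gamma_q(\Omega)$. If $\varphi:\Omega\to\Omega'$ is a conformal map between smooth domains, then $\varphi(\Gamma_q(\Omega))$ has the law of $\Gamma_q(\Omega')$.*

**Theorem 2.** *There is $C$ such that for $q\in[q_0,1]$ the following holds. Given the edges outside an annulus in $\Omega$ with radii $r\ge\delta$ and $Cr$, the annulus contains a loop surrounding its hole with probability at least $1/2$.*

### 1.2. Loop representation

Each edge is the diagonal of a square *tile*, which carries one of two pairs of arcs. By Euler's formula, the weight of a configuration is proportional to
$$e^{\theta\,\#\text{loops}},\qquad \theta=\tfrac12\log q .$$
Under $\mathbb P_1$ the tiles are independent and uniform. We paint clusters blue and dual clusters yellow; the tiles outside $\Omega$ are frozen yellow. The quarter turn $T$ about a tile center preserves loop weights and exchanges the colors.

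A *strand* is a piece of an interface. The *link pattern* of a disc is the pairing of its boundary points by the strands inside. We write $D_r(z)$ for the union of tiles with centers within distance $r$ of $z$, and $A(r,R)=D_R\setminus D_r$.

On the hexagonal lattice we use the same notation, with the triangles dual to the vertices in place of tiles. As in [KS], a *loop configuration with disorders* is a set of half-edges having odd degree exactly at some prescribed mid-edges. We always take the uniform measure. On a connected graph, the number of configurations is the same for every even set of disorders. In a simply connected region without interior disorders, the configuration consists of the interfaces of an independent coloring.

### 1.3. Percolation

Put $\eta=1/20$. We write $X\lesssim Y$ if $X\le CY$ with an absolute constant, once the mesh is small compared with the radii involved. How small may depend on the ratios of these radii.

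Besides the RSW and BK inequalities [G1], we use the following results.

**Proposition 3.** *Consider critical percolation on the hexagons and on the edges of $\mathbb Z^2$.*

1. *In the plane, the loops of both models converge to the same limit, $\mathrm{CLE}_6$* ([Sm1, CN] *for hexagons,* [O1] *for $\mathbb Z^2$*). *In a Jordan domain with one-colored boundary, the hexagonal loops have a conformally invariant limit* [CN].
2. *The probability that $2$, $4$ or $6$ alternating arms cross $A(r,R)$ is $\lesssim(r/R)^a$ with $a=0.24$, $1.2$ or $2.5$ respectively. For $2$ or $3$ arms in a half-plane one can take $a=0.95$ or $1.95$* ([SW], *carried over to $\mathbb Z^2$ by part 1*).
3. *The limit configuration is a measurable function of its restriction to the complement of a smooth arc* ([SS], *stated there for crossings of quads, which carry the same information as loops* [GPS, HS]).

**Lemma 4.** *In a smoothly bounded, simply or doubly connected domain $U$, the joint law of connections between given boundary arcs has the same conformally invariant limit on both lattices. In the simply connected case, so do the loops obtained with a yellow exterior.*

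*Proof.* Nesting determines the colors of the macroscopic loops up to a global exchange, which is a symmetry up to a shift by half a mesh. So the colored loops converge too.

Cut the loops along $\partial U$. Suppose a macroscopic strand passes within $\varepsilon$ of $\partial U$ without crossing it nearby, or two such strands end within $\varepsilon$ of each other. Then one of $O(1/\varepsilon)$ boundary boxes emits three arms in a half-plane, and the probability of this tends to $0$ with $\varepsilon$. Hence the macroscopic strands in $U$ and the order of their endpoints have the same limit on both lattices. Two strands bound the same cluster exactly when no third one separates them. So the strands determine the connections, and the loops up to a small error.

Conformal invariance is known for simply connected $U$. Otherwise cut $U$ along a smooth arc. The cut domain and a neighborhood of the arc are both simply connected. A conformal map therefore preserves both the law in the cut domain and the rule, given by Proposition 3(3), that restores the configuration across the arc. ∎

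## 2. Discrete holomorphicity

In this section the lattice is hexagonal. We first record a variant of the recoloring used in [KS] for Hölder continuity.

**Lemma 5.** *If an odd number of strands cross $A(r,R)$, then at least $3$ do so with probability $\lesssim(r/R)^{0.24}$, and at least $5$ with probability $\lesssim(r/R)^{1.2}$.*

*Proof.* In a slightly smaller annulus, the configuration is uniform among all those of odd parity. Scan the inner boundary and follow its strands until $j\in\{2,4\}$ crossings are found. If a further crossing exists, add modulo $2$ a crossing path that avoids the explored set and depends only on it. The result has even parity and the same exploration, so the map is injective. The two parity classes have equal size, and even configurations are percolation interfaces. ∎

A *core* of radius $h$ is a connected union of triangles in $D_h(0)$ that contains $0$ and has connected complement. Some of its boundary mid-edges are marked and called *legs*. We remove the core from the unit disc and put disorders at the legs. Below, $h$ is small. Estimates hold as $\delta\searrow0$ with $h$ and the angles fixed, uniformly in the core.

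**Definition 6.** Let $m\in\{3,4\}$. Put further disorders at boundary mid-edges $u_1,\dots,u_{m-1}$, with angles $t_1<\dots<t_{m-1}<t_1+2\pi$, and at a mid-edge $z$. Let $\mathcal A$ be the event that all $m$ of them are linked to legs.

Lift $z$ to the universal cover, and number the lifts of the $u_j$ and of the legs counterclockwise by integers. On $\mathcal A$, let $z$ lie between the strands of $u_k$ and $u_{k+1}$ and be linked to the leg numbered $\ell$. The *observables* are
$$F^\pm(z)=\mathbb E\big[\mathbf 1_{\mathcal A}\,\lambda^{\ell-k}\nu^{\pm k}\big],\qquad \nu=e^{i\pi/3},\quad\lambda=e^{2\pi i\sigma}.$$
We allow $\lambda\ne1$ only if the core has exactly $m$ legs.

**Lemma 7** (Discrete holomorphicity). *Let $\tau=e^{2\pi i/3}$, and let $z_1,z_2,z_3$ be the mid-edges around an interior vertex $v$ in counterclockwise order. Then*
$$\sum_j\tau^jF^-(z_j)=\sum_j\tau^{-j}F^+(z_j)=0 .$$

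*Proof.* Add the half-edge $vz_j$ modulo $2$ to a configuration with a disorder at $z_j$. As in [KS], this groups the configurations into triples, in which $v$ has degree $1$ or $3$.

The three weights are equal if the degree is $1$, or if $v$ is joined to three legs. They are also equal if two strands at $v$ form a loop: on $\mathcal A$ this loop avoids the strand of $u_1$ and is therefore contractible. Such triples contribute zero. If $v$ is joined to two of the $u_j$, then $\mathcal A$ fails in all three configurations.

It remains to treat $v$ joined to one $u_j$ and two legs. Say $z_1$ leads to $u_j$, so that $\mathcal A$ fails for $z_1$. Passing from $z_3$ to $z_2$ moves the disorder to the counterclockwise side of the strand of $u_j$. Thus $k$ increases by $1$, and so does $\ell$ if there are $m$ legs. The triple contributes a multiple of $\tau^2\nu^{-1}+\tau^3=0$. The second identity follows by conjugation. ∎

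When $z$ is on the boundary at angle $t_m$, put $X(t_1,\dots,t_m)=\mathbb E[\mathbf 1_{\mathcal A}\lambda^{\ell-k}]$. If there are $m$ legs, then $X=\lambda\,\mathbb E[\mathbf 1_{\mathcal A}\lambda^j]$, where the *twist* $j$ is such that the $i$-th boundary point is linked to leg $i+j$. So $X$ is a symmetric function of the angles, and it is multiplied by $\lambda$ when one angle increases by $2\pi$.

**Lemma 8.** *Let $\alpha=(m-1)/6$ and $P(w)=\prod_{j<m}(1-we^{-it_j})^{1/3}$. Suppose that for $|z|\approx2h$ the strands of $u_1,\dots,u_{m-1}$ all reach $D_{3h}$ with probability at most $B$. Then*
$$X=|P(e^{it_m})|\sum_{l\in\sigma+\mathbb Z}g_le^{ilt_m}+o(1),\qquad |g_l|\le CB(2h)^{\alpha+|l|},$$
*where, with a constant $c$ depending only on $m$,*
$$g_l=c\,e^{-i(t_1+\dots+t_{m-1})/6}\oint_{|w|=2h}w^{\alpha-l}\,\frac{F^-(w)}{P(w)}\,\frac{dw}w. \tag{1}$$

*Proof.* Let $z,z'$ lie in a small disc or boundary half-disc $W$ containing no other disorder. Adding a path from $z$ to $z'$ in $W$ is a bijection of configurations. It preserves the weight unless at least three strands join $W$ to other disorders. In the interior this is unlikely by Lemma 5. At the boundary, take $z'$ on the boundary; two of these strands then enclose a long one-colored path, which is unlikely by RSW.

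So $F^\pm$ are equicontinuous on $\{3h/2\le|z|\le1\}$ away from the $u_j$. By Lemma 7 and Morera's theorem, as in [KS, §3], subsequential limits of $F^-$ are holomorphic and those of $F^+$ antiholomorphic. We argue with these limits.

On the arc between $u_k$ and $u_{k+1}$ we have
$$F^\pm=\nu^{\pm k}X,\qquad P(e^{it})=|P|\,e^{i\alpha t}\nu^{-k}e^{-ic_0},$$
where $c_0=(t_1+\dots+t_{m-1})/6+\text{const}$. Hence the functions
$$Y=e^{-ic_0}w^\alpha F^-/P,\qquad \widetilde Y=e^{ic_0}\bar w^{\alpha}F^+/\bar P$$
both equal $X/|P|$ on the unit circle. Thus $\widetilde Y(1/\bar w)$ continues $Y$ holomorphically to $2h\le|w|\le1/(2h)$. The singularities at the $u_j$ are removable, since they are of order at most $1/3$. The monodromy of $Y$ is $\lambda$, so $Y=\sum_{l\in\sigma+\mathbb Z}g_lw^l$. On both boundary circles $|Y|\le CBh^\alpha$, and Cauchy's estimates finish the proof. ∎

Now mark angles $t=(t_1<\dots<t_4)$ on the outer circle of $\{h<|w|<1\}$, and $t'$ on the inner one. Color the arcs alternately, with $(t_1,t_2)$ and $(t_1',t_2')$ blue. Let $p(h;t,t')$ be the limiting probability that all four strands cross the annulus. It exists by Lemma 4 and is symmetric in $t,t'$ by inversion. Put
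$$\Delta(t)=\prod_{i<j}|e^{it_i}-e^{it_j}|^{1/3},\qquad \Sigma(t)=\sum_j t_j .$$
Let $V$ be the real span of $\Delta$, $\Delta\cos(\Sigma/2)$ and $\Delta\sin(\Sigma/2)$.

**Proposition 9.** *For every $t'$, the function $p(h;\cdot,t')$ is uniformly within $Ch^{2+\eta}$ of an element of $V$.*

*Proof.* We use the following remark. Suppose that in Lemma 8 all terms except $l=\sigma$ sum to $O(E)$. Then
$$X=a\,\Delta\,e^{i\sigma\Sigma}+O(E) \tag{2}$$
with $a$ independent of the angles. Indeed, move one point to a position far from the others. The old value of $Xe^{-i\sigma\Sigma}$ is the new value times the ratio of the values of $\Delta$, up to $O(E)$, and this ratio is bounded. By symmetry any point can be moved, and boundedly many moves lead to a fixed configuration.

For $m=3$ we may take $B\lesssim h^{0.24}$. With $\lambda=1$, Lemma 8 then gives $X\lesssim h^{1/3+0.24}$ for every core. Conditioning on $D_{3h}$, we may thus take $B\lesssim h^{0.57}$ for $m=4$. Now (2) gives
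$$X=a\Delta+O(h^{2.07})\qquad(m=4,\ \lambda=1), \tag{3}$$
$$X=a\Delta e^{-i\Sigma/3}+O(h^{1.24})\qquad(m=3,\ \sigma=-1/3). \tag{4}$$

Next take $m=4$, $\lambda=-1$. Here $X$ is real, so
$$X=2|P|\operatorname{Re}\big(g_{-1/2}e^{-it_4/2}\big)+O(h^{2.57}).$$
To find $g_{-1/2}$, let $|z|=2h$. Reveal $D_{3h}$ and follow all strands from it until they leave $D_\rho$, for $\rho=6h,12h,\dots$ up to a small constant. Stop when at most three strands leave. By Lemma 5, the exploration reaches radius $\rho$ with probability $\lesssim(h/\rho)^{1.2}$. Its law does not depend on the $u_j$.

On $\mathcal A$, the explored set is a core with three legs, and $z$ is linked to an old leg inside it. So $\ell$ is known, and $k$ is a known constant minus the new twist $j$. The weight $(-1)^{\ell-k}\nu^{-k}$ is therefore a known multiple of $\tau^{-j}$. Applying (4) and summing over $\rho$, we get
$$F^-(z)=c(z)\,\Delta(t_1,t_2,t_3)\,e^{-i(t_1+t_2+t_3)/3}+O(h^{1.2}),$$
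with $c(z)$ independent of the angles. Insert this into (1), where $w^{\alpha-l}=w$ and $P=1+O(h)$. This gives
$$X=\Delta\operatorname{Re}\big(be^{-i\Sigma/2}\big)+O(h^{2.2})\qquad(m=4,\ \lambda=-1). \tag{5}$$

Finally, let the core be the disc $D_h$ with legs at $t'$. A uniform loop configuration corresponds to one of the two colorings of the inner arcs, each with probability $1/2$. On $\mathcal A$ the parity of the twist tells which. So $p=\lim\mathbb E[\mathbf 1_{\mathcal A}(1+(-1)^j)]$, and we conclude by (3) and (5). ∎

## 3. Four arms on the square lattice

We return to percolation on $\mathbb Z^2$. A *ring* is a doubly connected domain $U\setminus K$ with four marked points on each boundary component and alternately colored arcs. Let $\mathcal A$ be the event that all four strands cross it. This event is determined by which blue arcs are connected, and equally by which yellow arcs are. Mapping the ring onto a round annulus gives its *conformal data* $(h;t,t')$.

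**Lemma 10.** *Fix $r_0<r$ and $R_0>2r$. As $\delta\searrow0$, we have $\mathbb P_1(\mathcal A)-p(h;t,t')\to0$ uniformly over rings with $D_{r_0}\subset K\subset D_r$ and $D_{2r}\subset U\subset D_{R_0}$.*

*Proof.* We adapt the continuity argument of [SS], using two standard facts [P]. Connected sets of small diameter have small conformal images. Each boundary point of the round annulus is cut off by a circular arc of radius between $\varepsilon$ and $\sqrt\varepsilon$ whose preimage has small diameter.

Pass to a subsequence along which the conformal data and the inverse maps converge. By RSW, a one-colored path from afar is unlikely to reach a small conformal neighborhood of a marked point. This settles the case where two marked points merge.

Otherwise, paint the collar of conformal width $\varepsilon$ along each arc in the color of that arc. It suffices to show that this is unlikely to change $\mathcal A$. Indeed, Lemma 4 applies to the smooth ring that remains, and the same argument in the round annulus shows that $p$ is continuous.

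Paint one collar $N$ at a time, say along a blue arc $I$. A change requires a blue path from another arc that reaches $N$ but is not connected to $I$. We may discard small neighborhoods of the ends of $I$. Cover the rest of $I$ by the middle thirds of finitely many conformal half-discs $Q$, independent of $\varepsilon$. The path then crosses some $Q\setminus N$, from the semicircle to the part of the collar over the middle third.

Reveal the crossing blue clusters of $Q\setminus N$ from left to right, each by its leftmost crossing $\pi$. Their number is tight by BK. Given $\pi$, the collar and everything to the right of $\pi$ are unexplored. The endpoint of $\pi$ is cut off by a crosscut of small diameter. By RSW, with probability tending to $1$ as $\varepsilon\to0$, a small blue arc around this crosscut joins $I$ to $\pi$ on the right. So with high probability every crossing cluster is connected to $I$. ∎

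**Proposition 11.** *Suppose that $K\subset D_r$ reaches $\partial D_r$, and that $U\supset D_R$ has a boundary point on $\partial D_R$. Then*
$$|\mathbb P_1(\mathcal A\text{ in }U\setminus TK)-\mathbb P_1(\mathcal A\text{ in }U\setminus K)|\lesssim(r/R)^{2+\eta}.$$

Here $T$ also exchanges the colors on $K$, and the radii $r_0,R_0$ of Lemma 10 are among those involved in $\lesssim$.

*Proof.* We may assume $r/R$ is small; note that $h\asymp r/R$. By Lemma 10 it suffices to compare two values of $p$.

Let $\Phi$ uniformize the ring. Let $\varphi$ map $U$ onto the unit disc with $\varphi(0)=0$, $\varphi'(0)>0$. Let $g\sim z/\operatorname{cap}K$ map the exterior of $K$ onto the exterior of the unit disc. For $2r\le|z|\le R/2$, each of $|\Phi|$, $|\varphi|$, $h|g|$ is comparable to $|z|/R$.

The function $\log(\Phi/\varphi)$ is imaginary on $\partial U$. In the coordinate $\varphi$ it extends by reflection, so its $k$-th Laurent coefficient is $O((Ch)^{|k|})$. Rotate $\Phi$ to make the constant term vanish. The function is then $O(h)$ in $C^1$ on the unit circle, and its mean over circles $|z|=\text{const}$ is $O(h)$. Likewise $\log(\Phi/(hg))=i\beta+O(h)$, both on the inner boundary and in the mean. The means of $\log(\varphi/z)$ and $\log(g/z)$ are $\log\varphi'(0)$ and $-\log\operatorname{cap}K$. Therefore
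$$he^{i\beta}=\varphi'(0)\operatorname{cap}K\,(1+O(h)).$$

So replacing $K$ by $TK$ changes the conformal data in three ways:

- It turns $t'$ by $\pi/2$ and exchanges the inner colors. This adds $4\pi$ to $\Sigma(t')$ and does not change elements of $V$.
- It moves $t$ and $t'$ by circle maps that are $O(h)$-close to the identity in $C^1$. This changes an element of $V$ by $O(h)$ times its norm, and the relevant norms are $O(h^{1.2})$ by the four-arm bound.
- It multiplies $h$ by $1+O(h)$.

By Proposition 9 and symmetry, the first two change $p$ by $O(h^{2+\eta})$. For the third we may assume the angles $t$ are well separated, since an element of $V$ is determined by its values at three such configurations.

Freeze a collar of width $\varepsilon=O(h)$ along the outer circle, one box of size $\varepsilon$ at a time. Let a box be at distance about $j\varepsilon$ from the marked points, $j\ge1$. If freezing it changes $\mathcal A$, then three independent events occur:

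- three arms in a half-plane go from the box to distance of order $j\varepsilon$;
- two arms in a half-plane go from there to a fixed distance;
- four arms cross $A(2h,1/2)$.

The total probability is $\lesssim h^{1.2}\sum_{j\le C/\varepsilon}j^{-1.95}(j\varepsilon)^{0.95}\lesssim h^{2.1}$. ∎

**Corollary 12.** *Let $f$ be a function of the link pattern of $D_R$ with $|f|\le1$. Let $\psi(\zeta)$ be its $\mathbb P_1$-expectation given the tiles $\zeta$ in $D_r$. Then*
$$\operatorname{osc}\sum_{j=0}^3\psi\circ T^j\lesssim(r/R)^{2+\eta}.$$

*Proof.* Compare $\zeta$ and $\zeta'$ using the same tiles in $A(r,R)$. Follow all strands from $\partial D_R$ until they return or enter $D_\rho$, for $\rho=R/2,R/4,\dots$. Stop at the first radius $\rho_2$ reached by at most four strands. Explore outwards from $\partial D_r$ in the same way, stopping at $\rho_1$.

By the six-arm bound, a pair $\rho_1\ll\rho_2$ has probability $\lesssim(r/\rho_1)^{2.5}(\rho_2/R)^{2.5}$. The radii come within a bounded ratio before both explorations stop with probability $\lesssim(r/R)^{2.4}$.

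If either exploration leaves fewer than four strands, $f$ is the same for $\zeta$ and $\zeta'$. Otherwise we obtain a ring. The two values of $f$ differ only if $\mathcal A$ occurs and $\zeta,\zeta'$ join the four inner strands differently. The difference is then $\pm b$, where $|b|\le2$ depends only on the outer exploration. The sign tells whether $\zeta$ joins the blue or the yellow inner arcs.

Turning $\zeta,\zeta'$ and the inner exploration by $T$ preserves probabilities and reverses the sign. So the four turns contribute $\pm b\sum_j(-1)^j\mathbb P_1(\mathcal A\text{ in }U\setminus T^jK)$, which is $\lesssim(\rho_1/\rho_2)^{2+\eta}$. Sum over $\rho_1$ and $\rho_2$. ∎

## 4. Theorem 1 for homotopy classes

Fix a finite set $Z\subset\Omega$ of *punctures*, each moved on the lattice to a nearest tile corner. Let $[\Gamma]_Z$ be the list of free homotopy classes in $\mathbb C\setminus Z$ of the loops that wind around at least two punctures.

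Let $\chi$ be smooth and increasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Let $\mathbb P^s$ be the measure with weight $e^{\theta N_s}$, where
$$N_s=\sum_\ell\chi(\operatorname{diam}\ell/s).$$
Thus $\mathbb P^{\delta/2}=\mathbb P_q$, while for large $s$ the small loops are unweighted. The following estimate is proved in Section 5.

**Proposition 13.** *Let $q\in[q_0,1]$ and $\delta/2\le s\le s_0$. For each tile center $z$, let $\gamma_z$ be a function of loops, bounded by $1$ and vanishing unless $s/4\le\operatorname{diam}\ell\le2s$. Put*
$$g_z=\sum_{\ell:\ \operatorname{dist}(z,\ell)\le s}\gamma_z(\ell)/n_s(\ell),$$
*where $n_s(\ell)$ is the number of tile centers within distance $s$ of $\ell$. For every event $E$ determined by $[\Gamma^\delta]_Z$,*
$$\sum_z|\operatorname{Cov}^s(\mathbf 1_E,g_z)|\le Cs^{\eta/2-1}.$$
*If each $\gamma_z$ is invariant under the quarter turn about $z$, the bound improves to $Cs^{\eta/3}$. The constants $C,s_0$ are uniform over compact smooth families of pairs $(\Omega,Z)$.*

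**Proposition 14.** *For $q\in[q_0,1]$, the law of $[\Gamma^\delta]_Z$ has a conformally invariant limit.*

*Proof.* The derivative $s\frac d{ds}\mathbb P^s(E)$ is a covariance of the invariant type above. Integrating, we get
$$|\mathbb P_q(E)-\mathbb P^s(E)|\le Cs^{\eta/3},$$
uniformly in $\delta$ and $E$.

Fix $s$. Under $\mathbb P_1$, the number of loops of diameter at least $s/4$ is bounded by a sum of $O(s^{-2})$ local crossing numbers. These have geometric tails by BK and split into boundedly many independent families. So the number has uniformly bounded exponential moments of some absolute order. The limiting percolation loops almost surely avoid $Z$. For small $\theta$, Lemma 4 therefore gives
$$\lim_{\delta\searrow0}\mathbb P^s(E)=\Psi_s(\Omega):=\frac{\mathbb E[\mathbf 1_Ee^{\theta N_s}]}{\mathbb E[e^{\theta N_s}]},$$
with expectations over the percolation limit in $\Omega$. Hence $\mathbb P_q(E)$ converges to $\Psi(\Omega)=\lim_{s\to0}\Psi_s(\Omega)$. The convergence is uniform in $E$, so the limit is a probability law. It is invariant under similarities, since these only rescale $s$.

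Let $f$ map the unit disc conformally onto $\Omega$, and assume $f(0)=0$. It is smooth up to the boundary, with nonvanishing derivative [P]. Put $f_t(w)=f(tw)/t$ for $0\le t\le1$, let $\Omega_t$ be its image, and transport $Z$ and $E$ by these maps. The domain $\Omega_0$ is a disc.

The map $\varphi=f_{t+\epsilon}\circ f_t^{-1}$ is $O(\epsilon)$-close to the identity in $C^2$. Extend it smoothly to a neighborhood of $\overline{\Omega_t}$. By conformal invariance of percolation, $\Psi_s(\Omega_{t+\epsilon})$ is computed in $\Omega_t$ by replacing $N_s$ with $N_s^\varphi=\sum_\ell\chi(\operatorname{diam}\varphi(\ell)/s)$. Thus
$$\Psi_s(\Omega_{t+\epsilon})-\Psi_s(\Omega_t)=\theta\lim_{\delta\searrow0}\operatorname{Cov}^s(\mathbf 1_E,N_s^\varphi-N_s)+O_s(\epsilon^2).$$

For a loop of diameter at most $2s$ near $z$, we have $\operatorname{diam}\varphi(\ell)=|\varphi'(z)|\operatorname{diam}\ell+O(\epsilon s^2)$. Its contribution to $N_s^\varphi-N_s$ is therefore
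$$\big[\chi(|\varphi'(z)|\operatorname{diam}\ell/s)-\chi(\operatorname{diam}\ell/s)\big]+O(\epsilon s).$$
The bracket is $O(\epsilon)$ and invariant under the quarter turn. By the two bounds of Proposition 13, the covariance is $O(\epsilon s^{\eta/3}+\epsilon s\cdot s^{\eta/2-1})$.

Summing over steps and letting $\epsilon\to0$ gives $|\Psi_s(\Omega_1)-\Psi_s(\Omega_0)|\le Cs^{\eta/3}$. Now let $s\to0$. ∎

## 5. A priori estimates

In this section the tiles have side $1$, and $\Omega$, $Z$, $s$ are rescaled accordingly. We choose, in this order, large odd integers $M$ and $L_0$, a small $d>0$, and a bound on $|\theta|$. Numbered constants $C_1,C_2,\dots$ may depend on $M$ and $L_0$.

Put $L_k=L_0M^k$ and $r_k=4L_k$. Partition the tiles into nested squares of side $L_k$, called *$k$-cells*. We only consider levels with $L_{k+1}\le c/\delta$. Here $c=c(\Omega,Z,M)$ is so small that a disc of radius $100L_{k+1}$ meets at most one component of $\partial\Omega\cup Z$, and within it $\partial\Omega$ deviates from a line by less than $L_k$.

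### 5.1. Influence of a disc

For a disc $D$, let $\mathcal F_D$ be generated by the tiles outside $D$ and the homotopy classes in $D\setminus Z$ of the strands crossing $D$. These $\sigma$-fields decrease as $D$ grows. If $D$ contains at most one puncture, then $[\Gamma]_Z$ is $\mathcal F_D$-measurable.

Given $z$ and $r<R$, let $\rho$ be $\operatorname{dist}(z,\partial\Omega\cup Z)$ truncated to $[r,R]$. Put $b=\eta$ if the nearest point is a puncture, and $b=1+\eta$ otherwise. Define
$$\Lambda=(r/\rho)^{2+\eta}(\rho/R)^b,\qquad\Lambda'=(r/\rho)^{1+\eta}(\rho/R)^b .$$
Both are multiplicative over consecutive ranges of radii, and $\Lambda'^2\le\Lambda\le\Lambda'$.

Let $z$ run over an $r$-separated set in a disc of radius $O(R)$. The number of points with $\rho\approx a$ is $O(aR/r^2)$ near the boundary and $O(a^2/r^2)$ near a puncture. Summing over dyadic $a$,
$$\sum\Lambda\le C(r/R)^\eta\log(R/r),\qquad\sum\Lambda'\le C(R/r)^{1-\eta}. \tag{6}$$
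The first bound also holds for $\sum\Lambda'$ over points within $O(r)$ of a segment.

**Lemma 15.** *Let $L_k\le r<R\le4L_{k+1}$. Fix the tiles outside $D_R(z)$, and let $f$ be $\mathcal F_{D_R}$-measurable with $|f|\le1$. Put $\psi(\zeta)=\mathbb E_1[f\mid\zeta]$, where $\zeta$ denotes the tiles in $D_r$. Then $\operatorname{osc}\psi\lesssim\Lambda'$. If $\rho\ge2r$, then $\operatorname{osc}\sum_j\psi\circ T^j\lesssim\Lambda$.*

*Proof.* Near a puncture, $f$ does not depend on the tiles in $D_{2\rho}$ unless two strands cross $A(2\rho,R)$. Near the boundary it does not unless four strands do. In the latter case, apart from the ends of the annulus, the frozen tiles lie in a single sector between these strands. The other sectors give three arms in a half-plane. Either event has probability $\lesssim(\rho/R)^b$.

If $\rho\le8r$ we are done. Otherwise condition on the tiles outside $D_{\rho/2}$. Then $f$ is a function of the link pattern of this disc, and we apply the four-arm bound or Corollary 12. ∎

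### 5.2. Hybrid models

Fix a function $v$ with $|v|\le|\theta|$. For a $k$-cell $c$ with center $z_c$, put
$$H_c=\sum_{\operatorname{diam}\ell\le L_k}v(\operatorname{diam}\ell)\,\frac{|\ell\cap c|}{|\ell|},$$
where $|\cdot|$ is length. This depends only on the tiles within $2L_k$ of $z_c$. For a set $S$ of $k$-cells, put $H_S=\sum_{c\in S}H_c$.

Let $\mathcal C_k$ consist of the functions $H_S+\sum_{\operatorname{diam}\ell>L_k}W(\ell)$, with arbitrary $S$ and arbitrary $|W|\le|\theta|$. Then $\mathcal C_{k+1}\subset\mathcal C_k$, and $\sum_\ell v(\operatorname{diam}\ell)$ belongs to every $\mathcal C_k$.

For a nonzero $F\ge0$, let $\mathbb P_{H,F}$ be the probability measure proportional to $Fe^H$, with normalizing constant $\mathcal Z_H(F)$. We call $F$ *tame on* a set if changing the tiles in that set changes $F$ by a factor at most $2$. An *$r$-test at $z$* is an $\mathcal F_{D_r(z)}$-measurable $F$ that is tame on $D_{2r}(z)$.

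Suppose $G$ is $\mathcal F_{D_r}$-measurable and $\mathbb E_{H,F}G$ oscillates by at most $u$ over $r$-tests. If $\gamma$ is any one of these expectations, then
$$\mathbb E_{H,F}|G-\gamma|\le14u\quad\text{for all }r\text{-tests }F. \tag{7}$$
To see this, test with the indicator of a configuration outside $D_{2r}$, and with its product with $1+\mathbf 1_{G>\gamma}$.

Call a $k$-cell *crowded* if more than $K_0$ disjoint strands cross $A(L_k,100L_k)$ around its center. Here $\varepsilon_0$ is a small absolute constant and $K_0$ is large in terms of it.

**Proposition 16.** *The following hold at every level.*

$(D_k)$ *For each $k$-cell $c$ and each $S\not\ni c$, the quantity $\log\mathbb E_{H_S,F}\,e^{H_c}$ oscillates by at most $d$ over $r_k$-tests at $z_c$.*

$(E_k)$ *For $H\in\mathcal C_k$, a $k$-cell $c$ is crowded with probability at most $\varepsilon_0$, given the tiles outside $D_{100L_k}(z_c)$.*

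The proof is by induction and uses three lemmas. We write $Y^j$ for the $jL_k$-neighborhood of a set $Y$.

**Lemma 17.** *Assume $(E_j)$ for $j<k$. Let $H\in\mathcal C_k$, $\operatorname{diam}Y\le L_{k+3}$, and let $F$ be tame on $Y^8$. Let $N$ be the maximal number of disjoint strands of diameter at least $L_k/2$ in $Y^1$. Then $\mathbb E_{H,F}\,e^{N/C_1}\le C_1$. Consequently, deleting the terms $W(\ell)$ of the loops meeting $Y$ changes $\log\mathcal Z_H(F)$ by at most $C_2|\theta|$.*

*Proof.* Let $j<k$ and $n=M^{k-j}$. Each of the $N$ strands visits a self-avoiding chain of $\lfloor n/4\rfloor$ adjacent $j$-cells, and crosses the annulus around each of them.

Any family of cells contains a fixed proportion with disjoint annuli. Since $H\in\mathcal C_j$ and $\varepsilon_0$ is small, a union bound over chains shows that some chain is more than half crowded with probability at most $C_3n^2e^{-n}$. If no chain is, then counting visits to uncrowded cells gives $Nn\le C_3n^2$.

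So $\mathbb P(N>C_3n)\le C_3n^2e^{-n}$ for $n=M,\dots,M^k$. Also $N\le C_4M^k$ always. These bounds give exponential tails. The deleted terms sum to at most $|\theta|N$ in absolute value. ∎

**Lemma 18.** *Assume also $(D_k)$. Let $H\in\mathcal C_k$, and let $X$ be an annulus of outer radius at most $2L_{k+1}$. Obtain $H^\circ$ from $H$ by deleting $H_c$ for $z_c\in X^2$, and $W(\ell)$ for the loops meeting $X^{12}$. Then*
$$\log\mathcal Z_H(F)-\log\mathcal Z_{H^\circ}(F)=\text{const}+O(\varepsilon),\qquad\varepsilon=C_5(d+|\theta|),$$
*for all $F$ that are tame on $X^{20}$ and $\mathcal F_D$-measurable for every disc $D\subset X^6$.*

*Proof.* Delete the loop terms by Lemma 17. The remaining loop terms depend only on tiles outside $X^{12}$, so they can be absorbed into $F$. Then delete the $O(M^2)$ cells one at a time by $(D_k)$. ∎

Under $H^\circ$, the tiles in $X$ are distributed as in percolation, and $X$, its interior and its exterior are independent.

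This has the following consequence. Let $E$ be an event that is $\mathcal F_D$-measurable for all discs $D$ in $A(a,a')$, where $a'\le L_{k+1}$. Suppose $E$ implies an event $E'$ in $X=A(a+30L_k,a'-30L_k)$. Apply Lemma 18 to the indicator of a configuration outside $A(a,a')$, and to its product with $1+\mathbf 1_E$. This gives
$$\mathbb P_H\big(E\mid\text{tiles outside }A(a,a')\big)\le\mathbb P_1(E')+O(\varepsilon). \tag{8}$$

**Lemma 19.** *Under the same assumptions, let $r=r_k$, $3L_{k+1}\le R\le4L_{k+1}$ and $X=A(10r,R/2)$ around $z$. Let $\mu$ be the law of the tiles in $D_{10r}$ under $H^\circ$. Let $F$ be an $R$-test at $z$, and let $G$ depend only on the tiles in $D_{2r}$, with $\mathbb E_{H,F}|G|\le1$. Then $\mu|G|=O(1)$ and*
$$\mathbb E_{H,F}G=\mu(G)+\mu\big((G-\mu(G))\psi\big)+O(\Lambda+\varepsilon).$$
*The function $\psi$ is determined by $F$ and the terms of $H^\circ$ outside $D_{R/2}$, and satisfies the bounds of Lemma 15.*

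*Proof.* Apply Lemma 18 to $F$ times the indicator of a configuration in $D_{2r}$. It shows that the laws of these tiles under $\mathbb P_{H,F}$ and $\mathbb P_{H^\circ,F}$ have ratio $e^{O(\varepsilon)}$.

Under the second measure, the tiles in $D_{10r}$ have law $\psi\mu/\mu(\psi)$. Here $\psi$ is an average, over the tiles outside $D_{R/2}$, of functions as in Lemma 15. Normalize it by $\sup\psi=1$. Then $\psi\ge1/2$ by tameness, and $\mu(\psi)=1+O(\Lambda')$. Hence
$$\frac{\mu(G\psi)}{\mu(\psi)}=\mu(G)+\mu\big((G-\mu(G))\psi\big)+O(\Lambda'^2).\qquad∎$$

*Proof of Proposition 16.* Statement $(D_0)$ holds because $|H_c|\le C|\theta|L_0^2$. Given $(D_k)$ and the earlier $(E_j)$, statement $(E_k)$ follows from (8), RSW and BK. It remains to prove $(D_{k+1})$.

Let $Q$ be a $(k+1)$-cell, $S$ a set of other $(k+1)$-cells, and $F$ an $r_{k+1}$-test at $z_Q$. From both $H_S$ and $H_S+H_Q$, delete the loops of diameter larger than $L_k$ that meet $D_{7L_{k+1}}(z_Q)$. By Lemma 17 this costs at most $2C_2|\theta|$. The remaining loops of such diameter have the same weights in both models, and we absorb these weights into $F$. Then $F$ is an $R$-test at the center of every $k$-cell of $Q$, with $R=3L_{k+1}$.

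Switch on the $M^2$ cells of $Q$ in a uniformly random order. Let $S'$ be the set of $k$-cells that are on just before $c$. The increment of $\log\mathcal Z$ at this step is $\log\mathbb E_{H_{S'},F}G$, where
$$G=\mathbb E_{H_{S'}}\big[e^{H_c}\mid\mathcal F_{D_{r_k}(z_c)}\big].$$
The function $G$ depends only on the tiles in $D_{2r_k}(z_c)$. Put $\widetilde G=G/\mu(G)-1$. By $(D_k)$, (7) and Lemma 19, we have $\mu|\widetilde G|=O(d)$, and the increment equals
$$\log\mu(G)+\mu(\widetilde G\psi)+O(d\Lambda+d\varepsilon+d^2). \tag{9}$$

The first term does not depend on $F$. The second is always $O(d\Lambda')$, since $\mu(\widetilde G)=0$. If $z_c$ is within $20r_k$ of $\partial\Omega\cup Z$, this is $O(d\Lambda)$.

Suppose $z_c$ is farther than $20r_k$ from $\partial\Omega\cup Z\cup\partial Q$. The function $\psi$ does not depend on the order, because $Q\subset D_{R/2}(z_c)$. The law of $S'$ near $c$ is invariant under the quarter turn about $z_c$. So the average of the signed measure $\widetilde G\mu$ over the order is invariant too. It has total mass $0$ and variation $O(d)$. By Lemma 15, the average of the second term in (9) is $O(d\Lambda)$.

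Now sum over $c$ using (6), with $\Lambda'$ for the cells near $\partial Q$. The oscillation in $(D_{k+1})$ is at most
$$C\,d\,M^{-\eta}\log M+C_6(d^2+|\theta|).$$
This is at most $d$ by the order in which the parameters were chosen. ∎

This fixes $q_0$, independently of $\Omega$ and $Z$.

*Proof of Theorem 2.* The conditional law does not change if we enlarge $\Omega$ and keep the new edges closed. So we may assume all relevant levels are allowed. For large $C$, the annulus contains some $A(L_k,L_{k+1})$. Apply (8) to the event that this annulus contains no loop surrounding its hole. By RSW, $\mathbb P_1(E')\le1/4$ for large $M$. ∎

*Proof of Proposition 13.* Take $v(x)=\theta\chi(x/s)$ and $H=\theta N_s$. Fix $z$, and choose the cells so that $z$ is a center at every level. Let $k$ be the least level with $L_k\ge8s$, and let $J$ be the last allowed level. Let $u_j$ be the oscillation of $\mathbb E_{H,F}\,g_z$ over $r_j$-tests at $z$.

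Since $n_s(\ell)\ge cs^2$, Lemma 17 at level $k-2$ gives $u_k\le C_7s^{-2}$. For $k<2$ this bound is trivial.

For $j\ge k$, put $G=\mathbb E_H[g_z\mid\mathcal F_{D_{r_j}}]$. A loop that meets $D_{r_j}$ and leaves $D_{2r_j}$ has weight $e^\theta$ whatever its shape. So $G$ depends only on the tiles in $D_{2r_j}$. Apply (7) and Lemma 19 with $R=r_{j+1}$. With $\Lambda,\Lambda'$ taken for the radii $r_j,r_{j+1}$, we get
$$u_{j+1}\le C(\Lambda'+\varepsilon)u_j .$$

If $\gamma_z$ is invariant, we may replace $\Lambda'$ by $\Lambda$. Indeed, either $D_{20r_j}$ meets $\partial\Omega\cup Z$ and the two are comparable, or both $G$ and $\mu$ are invariant under the quarter turn. Since $\Lambda\ge M^{-3}\ge\varepsilon$ and $M$ is large, the factor in each step is at most $M^{\eta/2}\Lambda'$, or $M^{\eta/2}\Lambda$ in the invariant case.

The functions $1$ and $1+\mathbf 1_E$ are $r_J$-tests. Hence
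$$|\operatorname{Cov}^s(\mathbf 1_E,g_z)|\le2u_J\le2C_7s^{-2}(r_J/r_k)^{\eta/2}\Lambda',$$
now with radii $r_k,r_J$, and with $\Lambda$ in the invariant case. Split the tile centers into $O(r_k^2)$ sets that are $r_k$-separated, and apply (6). The ratio $r_k/r_J$ is comparable to $s$ in the original units, which gives both bounds. ∎

## 6. Theorem 1 for curves

*Proof of Theorem 1.* Apply Lemma 17 on successive levels. It shows that $K$ disjoint strands cross $A(r,R)$ with probability at most $C_K(r/R)^{a(K)}$, where $a(K)\to\infty$. It also makes the number of macroscopic loops tight. So the laws of $\Gamma^\delta$ are tight by the criterion of [AB].

Similarly, (8) and the arm bounds give the exponent $\eta/2$ for two strands and $1+\eta/2$ for four. Every subsequential limit $\Gamma$ therefore has two properties:

1. a fixed point almost surely lies on no loop;
2. the double points of each loop form a set of zero length.

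By the first property, $[\Gamma]_Z$ has the law found in Proposition 14. We show that these laws determine the law of any collection with the two properties.

First, every nonconstant closed subarc $\gamma$ of a loop winds around some open set. Choose a line that avoids the double points and separates two points of $\gamma$. The two arcs of $\gamma$ between these points meet the line in disjoint compact sets, and each has net crossing number $\pm1$. So the winding number is not constant along the line.

Take a square grid of mesh $2^{-j}$ with no vertex on $\partial\Omega$, and let $Z_j$ be its set of vertices in $\Omega$. Replace each class in $[\Gamma]_{Z_j}$ by its non-backtracking representative through the centers of the squares. We claim that the resulting collections $\Gamma_j$ converge to $\Gamma$.

Lift a loop to the universal cover of the plane punctured at the grid vertices, which is a tree of squares. For large $j$, every subarc of at most one period with both ends in one lifted square has diameter at most $\varepsilon$. Otherwise a limit of such subarcs would be closed and nonconstant, with zero winding around every point off it. This contradicts the previous observation.

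Parametrize the representative by the times at which the loop first enters its successive squares. The two curves are then within $\varepsilon+O(2^{-j})$ of each other. Only finitely many loops have diameter larger than $\varepsilon$, and each of them eventually winds around two punctures. Smaller loops have small representatives. This proves the claim.

Thus all subsequential limits coincide, which defines $\Gamma_q(\Omega)$. If $\varphi:\Omega\to\Omega'$ is conformal, then $\varphi(\Gamma_q(\Omega))$ also has the two properties. By Proposition 14, its homotopy classes have the same laws as those of $\Gamma_q(\Omega')$. So the two collections have the same law. ∎
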